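\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\F{\mathbb F}
\def\cC{\mathcal C}
\def\cF{\mathcal F}
\def\tH{\widetilde H}
\DeclareMathOperator{\rank}{rank}

\title{$(S^5,\xi_{std})$ has a second closed Reeb orbit unless the first has index zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a Reeb flow on $(S^5,\xi_{std})$ has at least two simple closed orbits unless its only one is non-degenerate, elliptic and of Conley--Zehnder index $0$, and that every Reeb flow on a non-trivial quotient $(S^5/\Gamma,\xi_{std})$ has at least two simple closed orbits.
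\end{abstract}

\section{Introduction}
Every Reeb flow on $(S^{2n-1},\xi_{std})$, equivalently on a compact star-shaped hypersurface in $\R^{2n}$, has a closed orbit by a theorem of Rabinowitz \cite{R}. A long-standing conjecture predicts at least $n$ simple closed orbits, which is the number on an irrational ellipsoid. In dimension three, this was proved by Cristofaro-Gardiner and Hutchings \cite{CGH}, and again by Ginzburg, Hein, Hryniewicz, and Macarini \cite{GHHM} and by Liu and Long \cite{LL}.

In higher dimensions, the known results need an extra hypothesis, usually of one of two kinds. The first kind is convexity. Multiple orbits on convex hypersurfaces were found by Ekeland and Hofer \cite{EH}, Long and Zhu \cite{LZ}, and Wang, Hu, and Long \cite{WHL}, among others. \c{C}ineli, Ginzburg, and G\"urel \cite{CGG1} proved the conjecture for dynamically convex flows, where all indices are at least $n+1$. The second kind is non-degeneracy of all orbits and all their iterates. It gives two orbits \cite{HL,Gu,AGKM}, and $n$ orbits if certain indices are absent, see \cite{AM} and the references therein. Without such hypotheses, even the existence of a second orbit is open for every $n\ge 3$, see \cite[\S 1.1]{CGG2} and \cite[\S 1]{AM}. The difficulty is that the iterates of a single orbit may have low index and may degenerate at resonances. In this paper, we reduce the problem on $S^5$ to one type of orbit, and we solve it on all other five-dimensional spherical space forms. All contact forms are smooth and induce the standard co-orientation.

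\begin{theorem}\label{thm:main}
Suppose a contact form on $(S^5,\xi_{std})$ has exactly one simple closed Reeb orbit $x$. Then $x$ is non-degenerate, its Conley--Zehnder index is $0$, and its mean index lies in $(0,\frac23)$. Moreover, its two pairs of Floquet multipliers are roots of unity of orders $d_1,d_2$ with $1<d_1<d_2$.
\end{theorem}

Here non-degeneracy refers to $x$ and not to its iterates. Thus there is a second orbit as soon as one simple orbit is degenerate, or is not elliptic, or has non-zero index. In particular, every contact form on $(S^5,\xi_{std})$ without closed orbits of index $0$ has two simple closed orbits, however degenerate it is. We are not able to exclude the remaining case, so the problem on $S^5$ itself is not completely settled here, see Remark \ref{rmk:left}.

The proof has two parts.

Symplectic part: We study sublevel sets $Y_t$ of a finite-dimensional reduction of the action functional. Every cohomology class of $Y_t$ dies at a higher level, which bounds the rank of $H^*(Y_t)$ in terms of a fixed number of iterates of $x$. By Smith theory, the rank is then constant on long intervals. This forces the Morse type numbers to be $2$-periodic from degree $2$ on. However, the equivariant symplectic homology of the sphere only starts in degree $4$. Hence there is one more cancelling pair of generators in degrees $(1,2)$ than in degrees $(j,j+1)$ for large odd $j$.

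Topological part: A cancelling pair that is separated by the level $t$ produces $p$-torsion of the same parity at the level $pt$. Counting torsion summands gives a Smith inequality for each parity. It implies that the pairs in degrees $(1,2)$ can not all be separated by one level. On the other hand, the index iteration formula shows that they can be, unless $x$ is as in the theorem.

\begin{remark}
The use of a rank bound and the Smith inequality to find long intervals of constant rank is due to \cite{CGG1}, and builds on the work of Shelukhin \cite{Sh}. In \cite{CGG1}, dynamical convexity is then used to show that the rank is one. In our case the rank may be large, and Proposition \ref{prop:Smith} takes over that role. Sublevel sets of homogeneous generating functions go back to Givental \cite{Giv}.
\end{remark}

The orbit left open by Theorem \ref{thm:main} is incompatible with a free symmetry. This gives a result with no hypothesis on the contact form.

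\begin{theorem}\label{thm:quotient}
Let $\Gamma\subset U(3)$ be a non-trivial finite group acting freely on $S^5$. Then every contact form on $(S^5/\Gamma,\xi_{std})$ has at least two simple closed Reeb orbits.
\end{theorem}

For lens spaces, two orbits were previously known under dynamical convexity \cite{ALM} or non-degeneracy \cite{AGKM}.

\section{Proof of Theorem \ref{thm:main}}\label{s2}
In this section, $x$ is the only simple closed orbit, and we scale its period to $1$. Let $P$ be its linearized return map and $\Delta$ its mean index. We use $\mu_-\le\mu_+$ for the lower and upper semi-continuous extensions of the Conley--Zehnder index $\mu$, so that $\mu_+(x^k)-\mu_-(x^k)=\dim\ker(P^k-1)$.

We need the index iteration formula \cite[Chapters 8, 9]{Lo} in the following form. Let $\kappa\le 2$ be the number of pairs of multipliers on the unit circle. We can write these pairs as $e^{\pm2\pi i\theta_j}$ with $\theta_j\in\R$, in such a way that $\Delta=h+2\sum\theta_j$ for an integer $h$, with $h=0$ if $\kappa=2$, and the following holds. Set
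$$c_k=kh+\sum_{j=1}^\kappa\big(\lfloor k\theta_j\rfloor+\lceil k\theta_j\rceil\big),\qquad \nu_k=\#\{j\mid k\theta_j\in\Z\},$$
and let $d(k)$ be the least common multiple of the orders of the multipliers $\lambda$ with $\lambda^k=1$, or $1$ if there are none. Then $\mu_\pm(x^k)-c_k$ depends only on $d(k)$, and
\begin{equation}\label{eqn:index}
k\Delta-2\le c_k-\nu_k\le\mu_-(x^k)\le\mu_+(x^k)\le c_k+\nu_k\le k\Delta+2.
\end{equation}
The two outer inequalities are strict unless $\nu_k=2$.

Let $V_k$ be the rational local equivariant cohomology of $x^k$, graded by the Conley--Zehnder index. It is defined in \S\ref{ss:setup}. We say that degree $j$ \emph{occurs at} $k$ if $V_k^j\ne0$. The main step is the following.

\begin{proposition}\label{prop:key}
If $x$ is the only simple closed orbit, then the following holds.
\begin{enumerate}
\item We have $\Delta>0$, $\kappa\ge1$, and all $\theta_j$ are rational.
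\item If $\nu_k=2$, then only degrees $j$ with $|j-k\Delta|\le1$ occur at $k$.
\item Each of the degrees $1$ and $2$ occurs at two or more values of $k$.
\end{enumerate}
\end{proposition}

We also use two standard facts, which are verified in \S\ref{ss:setup}.

\begin{proposition}\label{prop:facts}
If $\nu_k=0$, then only degree $c_k$ can occur at $k$, and only if $c_k\equiv\mu(x)\bmod 2$. If $\nu_k=1$, then only degree $c_k+\epsilon$ can occur at $k$, where $\epsilon\in\{-1,0,1\}$ depends only on $d(k)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose $\kappa=1$, and let $d$ be the order of $e^{2\pi i\theta_1}$. At multiples $k$ of $d$, the only possible degree is $k\Delta+\epsilon$ with $\epsilon$ fixed. So any given degree occurs at no more than one multiple of $d$. At the other $k$, all degrees have the same parity. Hence one of the degrees $1,2$ occurs at most once, contradicting Proposition \ref{prop:key}.

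Therefore $\kappa=2$. Let $d_1\le d_2$ be the orders of the multipliers, and set $\delta=\theta_1+\theta_2=\Delta/2$. If $\nu_k=2$, then $k\Delta$ is a positive even integer, so degree $1$ or $2$ can only occur if $k\delta=1$. This happens for at most one $k$. Hence each of the degrees $1,2$ occurs at some $k$ with $\nu_k\le1$. Note that $c_k$ is even if $\nu_k=0$, and $c_k=2\lfloor k\delta\rfloor+1$ if $\nu_k=1$.

If $d_1=d_2$, then $\nu_k\le1$ implies $\nu_k=0$, and degree $1$ does not occur at such $k$. If $1=d_1<d_2$, then $\nu_k\le1$ implies $\nu_k=1$ and $d(k)=1$, so all degrees at such $k$ have the same parity. Both cases are impossible. Therefore $1<d_1<d_2$, and $x$ is non-degenerate.

Now degree $1$ occurs at some $k$ with $\nu_k=1$, say $k\theta_j\in\Z$. Since $c_k$ is odd, we have $\epsilon=0$ and $c_k=1$, i.e.\ $k\delta<1$. In particular $0<\delta<1$, so $\lfloor\theta_1\rfloor+\lfloor\theta_2\rfloor\in\{0,-1\}$. If the sum were $0$, then $\delta$ would be the sum of the fractional parts $\{\theta_1\}+\{\theta_2\}$, and $k\delta>k\{\theta_j\}\ge1$. Hence the sum is $-1$, and $\mu(x)=c_1=0$.

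Finally, we have seen that if degree $1$ occurs at $k$, then $k\ge2$ and $k\delta\le1$, with equality only if $\nu_k=2$. It occurs at two values of $k$, hence at some $k\ge3$. Thus $\delta\le\frac13$, and equality would give $\nu_3=2$, i.e.\ $d_1=d_2=3$. Therefore $\Delta<\frac23$.
\end{proof}

It remains to prove Propositions \ref{prop:key} and \ref{prop:facts}.

\subsection{Setup of the sublevel sets}\label{ss:setup}
We realize the Reeb flow as the flow of $\dot z=i\nabla H(z)$ on $\{H=1\}\subset\C^3$, where $H$ is homogeneous of degree $2$, and is smooth and positive away from $0$. Fix $r_1,r_2>0$ with $r_1|z|^2\le H\le r_2|z|^2$, and an integer $\Lambda\ge2r_2$ that is a Lipschitz constant for $\nabla H$. For $t>0$ and a loop $z:\R/\Z\to\C^3$, set
$$A_t(z)=\int_0^1\Big(\tfrac12\langle-i\dot z,z\rangle-tH(z)\Big)\,ds.$$
Non-zero critical points exist only when $t$ is an integer. They are the positive multiples of the loops $x(ts+s_0)$.

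Let $E_N$ be the space of loops with Fourier modes $|j|\le N$. We use the saddle point reduction \cite{AZ}, \cite[Chapter 4]{Lo}. For $N\ge\Lambda t$ and $v\in E_N$, the contraction principle shows that $A_t(v+\cdot)$ has a unique critical point $w_t(v)$ in $E_N^\perp$. The function $\bar A_t(v)=A_t(v+w_t(v))$ is $C^1$, invariant under the rotation of loops, and homogeneous of degree $2$. Its critical points correspond to those of $A_t$, and $\partial_t\bar A_t=-\int H<0$ for $v\ne0$. We define
$$X_t^N=\{v\in E_N\mid \|v\|_{L^2}=1,\ \bar A_t(v)<0\},$$
and let $Y_t^N$ be its unreduced suspension, based at a cone point. We omit $N$ when it is fixed. These $S^1$-spaces increase with $t$, and, by the same derivative formula, with $H$. \emph{We lower all cohomological degrees of $Y_t^N$ by $6N+3$.} Since $A_{pt}(z(p\,\cdot))=pA_t(z)$, we have
\begin{equation}\label{eqn:fixed}
(Y_{pt}^{pN})^{\Z_p}=Y_t^N,
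\end{equation}
where $\Z_p\subset S^1$ is the cyclic group of order $p$, and $S^1/\Z_p$ acts on the right side by rotation.

For $0<t'<t$, let $f$ be the function on $X_t\setminus\overline{X_{t'}}$ defined by $\bar A_{f(v)}(v)=0$. Its sublevel sets give the spaces $X_\bullet$. Its critical values are the integers $k$, and the critical set at level $k$ is one circle with isotropy group $\Z_k$. In particular, the equivariant homotopy type of $Y_t$ is constant for $k<t<k+1$, and it is that of a finite $S^1$-complex. We write $Y_{k\pm}=Y_{k\pm1/2}$.

Next we recall the local theory of Gromoll and Meyer \cite{GM1,GM2}, see \cite{V,LLW} for star-shaped hypersurfaces. Near the critical circle, the loops $v+w_t(v)$ avoid $0$, so $f$ is smooth. On a slice $U_k^+\oplus U_k^-\oplus U_k^0$, it takes the $\Z_k$-invariant form
$$k+|y^+|^2-|y^-|^2+g_k(y^0),$$
where $U_k^0\cong\ker(P^k-1)$, $g_k(0)=0$, and $0$ is an isolated critical point of $g_k$. By the index theorem \cite[Chapter 6]{Lo}, we have $\dim U_k^-=\mu_-(x^k)+6N+2$. The $\Z_k$-fixed part of $U_k^-$ is the negative space of $x$ for the cutoff $\lfloor N/k\rfloor$. Hence the generator of $\Z_k$ acts on the orientation of $U_k^-$ by the sign $o_k=(-1)^{\mu_-(x^k)-\mu_-(x)}$.

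The germ $g_k$ is a Lyapunov--Schmidt reduction of the functional $\cF(z)=\int\frac12\langle-i\dot z,z\rangle\big/\int H(z)$, so it can be chosen independently of $N$. Since $\cF(z(m\,\cdot))=m\cF(z)$, the restriction of $g_{mk}$ to the $\Z_m$-fixed subspace of $U^0_{mk}$ can be taken as $mg_k$. Therefore the finitely generated critical group
$$\cC_k=H^*\big(\{g_k\le0\},\{g_k\le0\}\setminus\{0\};\Z\big),$$
together with the action of the generator of $\Z_k$, depends only on $d(k)$. In particular, there are only finitely many of them. We will use the following two consequences.
\begin{enumerate}
\item[(L1)] For any field $\F$, the group $H^*(Y_{k+},Y_{k-};\F)$ is the suspended cohomology of a mapping torus of the local pair in the slice. It lies in degrees $[k\Delta-2,k\Delta+3]$, and its dimension is bounded in $k$.
\item[(L2)] The group $V_k:=H^*_{S^1}(Y_{k+},Y_{k-};\Q)$ is the $o_k$-eigenspace of the generator on $\cC_k\otimes\Q$, shifted up by $\mu_-(x^k)$. It lies in degrees $[\mu_-(x^k),\mu_+(x^k)]$. If a prime $p$ does not divide $k$ and $\cC_k$ has no $p$-torsion, then $H^*_{S^1}(Y_{k+},Y_{k-};\F_p)$ has the same graded dimension as $V_k$.
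\end{enumerate}
Recall also that $\cC_k\otimes\Q$ is non-zero in degree $0$, respectively $\dim U_k^0$, only if $g_k$ has a strict local minimum, respectively maximum, and then it has rank one.

\begin{proof}[Proof of Proposition \ref{prop:facts}]
If $\nu_k=0$, then $U_k^0=0$, and $V_k\ne0$ only if $o_k=1$. If $\nu_k=1$, then $\dim U_k^0\le2$, so $\cC_k\otimes\Q$ is concentrated in one degree by the last remark. The claim follows from (L2) and \eqref{eqn:index}.
\end{proof}

\subsection{Vanishing at a finite level}
Fix an integer $K$ such that $K(\lfloor t\rfloor+2)\ge\Lambda\big((r_2t+\pi)/r_1+1\big)$ for all $t\ge 0$. We call $(t,N)$ \emph{admissible} if $t>0$ is not an integer and $N\ge K(\lfloor t\rfloor+2)$. If $(t,N)$ is admissible with $k<t<k+1$, then so is $(t',mN)$ for every positive integer $m$ and every non-integer $t'\in(mk,mk+m)$.

\begin{proposition}\label{prop:vanish}
For admissible $(t,N)$, the following holds.
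\begin{enumerate}
\item $Y_{1/2}$ is equivariantly homotopy equivalent to a representation sphere, and $\tH^*_{S^1}(Y_{1/2};\Q)$ is a free $\Q[u]$-module on one generator of degree $3$. Here $u$ generates $H^2(BS^1)$.
\item We have $\Delta>0$. For any field $\F$, the group $\tH^*(Y_t;\F)$ lies in degrees $(t\Delta-3,t\Delta+3]$, and its dimension is bounded independently of $(t,N)$.
\item We have $\sum_{k<t}\chi(V_k)=t\Delta/2+O(1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $X_t(r)$ be the sublevel set for the Hamiltonian $r|z|^2$. The reduced function is then $\sum_j(\pi j-tr)|v_j|^2$, so $X_t(r)$ retracts equivariantly to the sphere of the modes $-N\le j<tr/\pi$. For small $t$, consider
$$X_t(r_1)\subset X_t\subset X_t(r_2)\subset X_{r_2t/r_1}.$$
Both composites of two consecutive inclusions are equivariant homotopy equivalences, hence so are all three inclusions. This proves (1).

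For general $t$, choose a non-integer $t'$ with $0\le t'-(r_2t+\pi)/r_1<1$. In the chain
$$X_t\subset X_t(r_2)\subset X_{t'}(r_1)\subset X_{t'},$$
the middle map includes a sphere into a sphere of higher dimension. So $\tH^*(Y_{t'};\F)\to\tH^*(Y_t;\F)$ is zero. If $\Delta\le0$, then every $V_k$ lies in degrees $\le2$, and the generator in (1) extends to $Y_{t'}$. It restricts to a non-zero ordinary class on $Y_{1/2}$, which is a contradiction. Hence $\Delta>0$.

By (1) and (L1), $\tH^i(Y_t;\F)$ vanishes for $i>t\Delta+3$. It also injects into $H^{i+1}(Y_{t'},Y_t;\F)$, to which only the $k>t$ with $k\Delta-2\le i+1$ contribute. There are no such $k$ if $i\le t\Delta-3$, and boundedly many if $i\le t\Delta+3$. This proves (2).

The sum in (3) is the Euler characteristic of $H^*_{S^1}(Y_t,Y_{1/2};\Q)$. This group has bounded dimension in each degree and vanishes in degrees above $t\Delta+2$. By (2), in degrees $i\le t\Delta-3$ it equals $\tH^{i-1}_{S^1}(Y_{1/2};\Q)$, which is $\Q$ for $i=4,6,\ldots$ and $0$ otherwise. This proves (3).
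\end{proof}

Part (3) is a form of the resonance identity \cite{V,LLW}. The next proof uses the following theorem \cite[Theorem 1.2]{GHHM}. Suppose a Reeb flow on $(S^{2n-1},\xi_{std})$ has an isolated simple closed orbit that is a \emph{symplectically degenerate maximum}, i.e.\ the local Floer homology of its return map is non-zero in degree $\Delta+n-1$. Then the flow has infinitely many simple closed orbits.

\begin{proof}[Proof of (1) and (2) of Proposition \ref{prop:key}]
Suppose that either no multiplier is a root of unity, or degree $k\Delta\pm2$ occurs at some $k$ with $\nu_k=2$. In the first case, $U^0_l=0$ for all $l$. In the second case, $g_k$ has a strict local extremum by \eqref{eqn:index}. Then so does $g_{kl}$ for all $l$, since $d(kl)=d(k)$, and by restriction so does $g_l$.

In either case, $\dim V_l\le1$ for all $l$ and $V_1\ne0$. Moreover, $V_l\ne0$ exactly when $\Z_l$ preserves the orientation of $U_l^-$ for minima, or of $U_l^-\oplus U_l^0$ for maxima. The fixed part of this space is the corresponding space for $x$. Hence all degrees that occur have the same parity. By (3) of Proposition \ref{prop:vanish}, they are even and $\Delta\le2$. Thus there is no cancellation, and $H^*_{S^1}(Y_t,Y_{1/2};\Q)\cong\bigoplus_{l<t}V_l$. For large $t$, this group vanishes in degrees $\le3$. So $V_1$ lies in a degree at least $4\ge\Delta+2$, and by \eqref{eqn:index} this degree is $\Delta+2$. Therefore $x$ is a symplectically degenerate maximum,\footnote{The local Floer homology of the return map is the critical group of a generating function, see \cite{GG}. Its degenerate part and $g_1$ are reductions of generating families for the same Lagrangian germ. Hence they have the same critical groups, and the degree shift is $\mu_-(x)$.} which is a contradiction.

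This proves (2), and shows that some $\theta_j$ is rational. By (L2), $\chi(V_k)$ depends only on $d(k)$ and the parity of $\mu_-(x^k)$, so it is periodic in $k$. Hence $\Delta\in\Q$ by (3) of Proposition \ref{prop:vanish}. Since $\kappa\le2$, all $\theta_j$ are rational.
\end{proof}

Let $T$ be a positive even integer with $T\theta_j\in\Z$ for all $j$. Then $T\Delta$ is even, and $V_{k+T}$ is $V_k$ shifted up by $T\Delta$. For $k\le T$, the group $V_k$ vanishes in degrees $\ge T\Delta+2$, by \eqref{eqn:index} and (2) of Proposition \ref{prop:key}. Therefore the Morse type numbers $m_j=\sum_{k\ge1}\dim V_k^j$ satisfy
\begin{equation}\label{eqn:periodic}
m_{j+T\Delta}=m_j\quad\text{for all } j\ge2.
\end{equation}

\subsection{A Smith inequality for each parity}
Let $p$ be a prime and $R$ the localization of $\Z$ at $p$. For admissible $(t,N)$ and $Y=Y_t^N$, the reduced Borel cochains of $Y$ over $R$ have a \emph{minimal model} $(M,\partial)$. This is a finitely generated graded free $R[u]$-module with a differential satisfying $\partial M\subset(p,u)M$, cf.\ \cite{AP}. To obtain it, retract the ordinary cochains onto a finite free $R$-complex whose differential vanishes mod $p$, and apply the homological perturbation lemma to the $u$-term of the equivariant differential. Then $M\otimes\Q$ and $M/p$ compute the equivariant cohomology over $\Q$ and $\F_p$, and the generators of $M$ correspond to a basis of $\tH^*(Y;\F_p)$.

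We write $\rho(Y)=\rank M$. Let $\sigma(Y)$ and $\tau(Y)$ be the ranks over $R[u]$ of $\partial:M^{ev}\to M^{odd}$ and $\partial:M^{odd}\to M^{ev}$. By the localization theorem, the restriction $\tH^*_{S^1}(Y_t;\Q)\to\tH^*_{S^1}(Y_{1/2};\Q)$ is an isomorphism after inverting $u$. Hence
\begin{equation}\label{eqn:ranks}
\rank M^{ev}=\sigma+\tau,\qquad\rank M^{odd}=\sigma+\tau+1,\qquad \rho=2\sigma+2\tau+1.
\end{equation}

\begin{proposition}\label{prop:Smith}
Let $(t,N)$ and $(pt,pN)$ be admissible, and set $Z=Y_t^N$ and $Y=Y_{pt}^{pN}$.
\begin{enumerate}
\item We have $\dim\tH^1_{S^1}(Z;\Q)\le\sigma(Z)$.
\item We have $\sigma(Z)\le\sigma(Y)$ and $\tau(Z)\le\tau(Y)$.
\item If $\rho(Z)=\rho(Y)$, then the differential of the minimal model of $Y$ vanishes mod $p$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $M'$ and $M$ be the minimal models of $Z$ and $Y$. A class of degree $1$ restricts to zero on $Y_{1/2}^N$, so it is $u$-torsion. The odd torsion is the torsion of the cokernel of $\partial:M'^{ev}\otimes\Q\to M'^{odd}\otimes\Q$. This is a sum of at most $\sigma(Z)$ graded cyclic $\Q[u]$-modules, each of dimension at most one in degree $1$. This proves (1).

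By \eqref{eqn:fixed}, $Z$ is the $\Z_p$-fixed set of $Y$. Outside $Z$, all isotropy groups have order prime to $p$. Therefore the restriction $\tH^*_{S^1}(Y;R)\to\tH^*_{S^1}(Z;R)$ is an isomorphism after inverting $u$, where $S^1$ now acts on $Z$ through $S^1/\Z_p$. The Borel construction for this action is pulled back along $BS^1\to B(S^1/\Z_p)$, which sends the generator to $pu$. By the Eilenberg--Moore theorem, its cochains are modeled by $M'$ with $u$ replaced by $pu$. All our degree shifts are odd, so parities agree. Consequently, the two $\Z/2$-graded complexes of free $R$-modules
$$M/(u-1)\qquad\text{and}\qquad M'/(u-p)$$
have isomorphic cohomology.

We count the cyclic summands of the odd torsion on both sides. The differentials are homogeneous in $u$, so substituting $1$ or $p$ for $u$ does not change their ranks. On the left, the count is $\sigma(Y)$ minus the mod $p$ rank of $\partial$ on the even part. On the right, the differential vanishes mod $p$ by minimality, so the count is $\sigma(Z)$. The even torsion gives the same relation for $\tau$. This proves (2). If $\rho(Z)=\rho(Y)$, then both mod $p$ ranks are zero by \eqref{eqn:ranks}, and (3) follows by homogeneity.
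\end{proof}

\subsection{Counting the cancellations}
Set $q=m_1-m_0+m_{-1}-\cdots$, which is a finite sum.

\begin{proposition}\label{prop:count}
For every admissible $(t_1,N_1)$, we have $\dim\tH^1_{S^1}(Y^{N_1}_{t_1};\Q)\le q-1$.
\end{proposition}

\begin{proof}
Choose a prime $p$ such that no $\cC_k$ has $p$-torsion and $(p-1)\Delta>T\Delta+10$.

\textbf{Step 1:} There is a long interval on which the differential vanishes mod $p$.

Let $k_1=\lfloor t_1\rfloor$. Consider the spaces $Y_t^{p^mN_1}$ with $m\ge0$ and non-integer $t\in(p^mk_1,p^mk_1+p^m)$. By Proposition \ref{prop:Smith}, each of them has $\sigma\ge\dim\tH^1_{S^1}(Y_{t_1}^{N_1};\Q)$. By Proposition \ref{prop:vanish}, $\rho$ attains its maximum on this family, say at $(t_2,N_2)$. Let $k_2=\lfloor t_2\rfloor$, and fix $N=pN_2$ from now on. For non-integer $t\in(pk_2,pk_2+p)$, the space $Y_t$ is in the family, and its fixed set has maximal $\rho$. By Proposition \ref{prop:Smith}, the differential of its minimal model vanishes mod $p$. In particular, $\tH^*_{S^1}(Y_t;\F_p)$ is free over $\F_p[u]$.

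Set $a=pk_2+\frac12$ and $b=pk_2+p-\frac12$. Let $M$ be the minimal model of $Y_a$, and $n_i$ the $R$-rank of its part of degree $i$. It suffices to show that $\sigma:=\sigma(Y_a)$ equals $q-1$.

\textbf{Step 2:} We have $m_{2i}=m_{2i+1}+1$ for all $i\ge1$.

The integers $k\in(a,b)$ are prime to $p$. By (L2), the kernel of $\tH^*_{S^1}(Y_{k+};\F_p)\to\tH^*_{S^1}(Y_{k-};\F_p)$ is finite-dimensional. It is a submodule of a free module, hence zero. So the cokernel in degree $i-1$ has dimension $\dim V_k^i$. Since $\tH^*_{S^1}(Y_b;\F_p)$ vanishes in degrees $\le b\Delta-3$, summing over $k$ gives
\begin{equation}\label{eqn:sum}
n_{i-1}=\sum_{a<k<b}\dim V_k^i\qquad\text{for }i\le b\Delta-4.
\end{equation}
Let $j$ lie in the interval $J=[a\Delta+4,b\Delta-4]$. Then degree $j$ only occurs at $k\in(a,b)$, so $m_j=n_{j-1}$. Moreover, all generators of $M$ have degree at most $j-1$. By \eqref{eqn:ranks}, $m_j$ equals $\sigma+\tau(Y_a)+1$ for even $j$ and $\sigma+\tau(Y_a)$ for odd $j$. The length of $J$ exceeds $T\Delta+2$, and $T\Delta$ is even. So the claim follows from \eqref{eqn:periodic}.

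\textbf{Step 3:} We have $\sigma=q-1$.

Fix an odd $j\in J$. We compute $\sum_{i\le j}(-1)^{i+1}m_i$ in two ways. By Step 2, it is $q-\frac{j-1}{2}$. On the other hand, $V_k$ lies in degrees below $j$ for $k<a$, and in degrees above $j$ for $k>b$. By \eqref{eqn:sum}, the sum equals
$$\sum_{i\le j-1}(-1)^in_i-\sum_{k<a}\chi(V_k).$$
The differential $M^{j-1}\to M^j$ has rank $\sigma$, since $j-1$ is even and no generator has larger degree. Hence
$$\sum_{i\le j-1}(-1)^in_i=\sigma+\sum_{i\le j-1}(-1)^i\dim\tH^i_{S^1}(Y_a;\Q)=\sigma+\sum_{k<a}\chi(V_k)-\frac{j-3}{2}.$$
The second equality comes from the long exact sequence of $(Y_a,Y_{1/2})$. Indeed, the relative group vanishes in degrees $\ge j$, and $Y_{1/2}$ contributes one class in each of the degrees $3,5,\ldots,j-2$. Therefore $q-\frac{j-1}{2}=\sigma-\frac{j-3}{2}$, as claimed.
\end{proof}

\begin{proof}[Proof of (3) of Proposition \ref{prop:key}]
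Fix an admissible $(t_*,N)$ with $t_*\Delta>5$. For each $i$, decompose the persistence module $t\mapsto\tH^i_{S^1}(Y_t;\Q)$ over non-integer $t\in[\frac12,t_*]$ into intervals, which we call bars of degree $i$. For $i\le2$, the module vanishes at both ends, and degree $i$ does not occur at any $k>t_*$. By the long exact sequence of $(Y_{k+},Y_{k-})$, $\dim V_k^i$ is the number of bars of degree $i$ starting at $k$ plus the number of bars of degree $i-1$ ending at $k$. Taking the alternating sum over $i\le 1$, we see that there are exactly $q$ bars of degree $1$.

By Proposition \ref{prop:count}, we have $q\ge1$, and no $t$ lies in all of these bars. Hence they do not all start at the same $k$, and they do not all end at the same $k$. Degree $1$ occurs at every starting point, and degree $2$ occurs at every end point. The claim follows.
\end{proof}

\begin{remark}\label{rmk:left}
In the case left open by Theorem \ref{thm:main}, the degrees $1$ and $2$ can interlace. For example, if $(\theta_1,\theta_2)=(\frac13,-\frac14)$, then $c_k=1$ for $k=3,4,6,8,9$ and $c_k=2$ for $k=7,10,11$. Two bars of degree $1$ can then be disjoint, and Proposition \ref{prop:count} gives no contradiction.
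\end{remark}

\section{Quotients}
In this section, we prove Theorem \ref{thm:quotient}. Assume a contact form on $S^5/\Gamma$ has exactly one simple closed orbit. We lift it to $S^5$, so that $H$ is $\Gamma$-invariant. The simple closed orbits on $S^5$ are then the translates of one orbit $x$, whose period we scale to $1$.

For $g\in\Gamma\setminus\{1\}$, the construction in \S\ref{ss:setup} applies equally to paths with $z(s+1)=gz(s)$. Here the modes have non-integer frequencies $\omega$, and we keep those with $|\omega|\le N$. We denote the resulting spaces by $Y_t^{g,N}$. Their critical levels are the $t>0$ for which some Reeb trajectory $\gamma$ satisfies $\gamma(t)=g\gamma(0)$.

\begin{proposition}\label{prop:one}
The orbit $x$ is the only simple closed orbit on $S^5$, and $\Gamma$ acts on it by time shifts.
\end{proposition}

\begin{proof}
The comparison with quadratic Hamiltonians in Proposition \ref{prop:vanish} shows that $Y_t^{g,N}$ is a homotopy sphere for small $t$, and that its cohomology dies at a larger level. So there is a critical level, i.e.\ $g$ preserves some closed orbit (this is well known, cf.\ \cite{ALM}). Hence $\Gamma$ is the union of the conjugates of the stabilizer of $x$. A finite group is not the union of the conjugates of a proper subgroup.
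\end{proof}

Thus all of \S\ref{s2} applies to $x$. Choose a prime $\ell$ dividing $|\Gamma|$, and $g\in\Gamma$ with $gx(s)=x(s+\frac1\ell)$. Then $G=\langle g\rangle$ has order $\ell$. From now on, coefficients are in $\F_\ell$. The group $G$ acts freely on the spheres of loops and of twisted paths. So for $Y=Y_t^N$ or $Y_t^{g,N}$, the fixed set $Y^G=S^0$ consists of the two cone points. We define
$$D(Y)=\dim\ker\big(\tH^*_G(Y)\to\tH_G^*(S^0)=H^*(BG)\big).$$
By the localization theorem, this kernel is the torsion of $\tH_G^*(Y)$ over the polynomial ring generated by $H^2(BG)$.

The second inequality below is an analogue of Shelukhin's inequality for the total bar length \cite{Sh}, with an equivariant parameter in place of the Novikov variable.

\begin{proposition}\label{prop:torsion}
The number $D(Y_t^N)$ is bounded over all admissible $(t,N)$. If $(t,N)$ and $(\ell t,\ell N)$ are admissible, then
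$$D(Y_{\ell t}^{\ell N})\ge D(Y_t^N)+D(Y_t^{g,N}).$$
\end{proposition}

\begin{proof}
By the Serre spectral sequence and Proposition \ref{prop:vanish}, $\tH^*_G(Y_t)$ has bounded dimension in each degree, and it vanishes in degrees $\le t\Delta-3$. The kernel defining $D$ is a quotient of $H_G^*(Y_t,S^0)$, which is the suspended cohomology of $X_t/G$. Since the action on $X_t$ is free, $H^*(X_t/G)$ vanishes above the top degree of $H^*(X_t)$ \cite[Chapter III, \S7]{Br}. So the kernel lies in degrees $(t\Delta-3,t\Delta+3]$, and $D$ is bounded.

For the inequality, let $W=\Z_\ell\times G$ act on $Y=Y_{\ell t}^{\ell N}$, where $\Z_\ell\subset S^1$. Let $B_0=\Z_\ell$, and let $B_1$ be generated by the rotation by $1/\ell$ composed with $g^{-1}$. As in \eqref{eqn:fixed}, we have $G$-equivariant identifications
$$Y^{B_0}=Y_t^N,\qquad Y^{B_1}=Y_t^{g,N}.$$
Let $S=\F_\ell[y_1,y_2]\subset H^*(BW)$ be generated by the Chern classes of faithful characters of the factors $\Z_\ell$ and $G$ respectively. Then $\mathbf H=\tH^*_W(Y)$ is a finitely generated graded $S$-module. Let $\mathbf T$ be its torsion submodule. For a subgroup $B\subset W$ of order $\ell$, let $\mathfrak p_B$ be the kernel of $S\to H^*(BB)$. It is generated by a linear form, and $\mathfrak p_G=(y_1)$. By the localization theorem \cite{Q}, \cite[Chapter 3]{AP}, we have
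$$\mathbf H_{\mathfrak p_B}\cong\tH_W^*(Y^B)_{\mathfrak p_B}.$$
For $B=G$, the right side is free, so $\mathbf T$ vanishes at $(y_1)$ and $\mathbf T/y_1\mathbf T$ is finite-dimensional. For $B=B_0$ or $B_1$, we have $W=B\times G$ and $\tH_W^*(Y^B)=H^*(BB)\otimes\tH_G^*(Y^B)$. As $H^*(BB)$ is free of rank $2$ over its polynomial part, $\mathbf T_{\mathfrak p_B}$ has length $2D(Y^B)$.

For large $i$, the number $\dim\mathbf T^i+\dim\mathbf T^{i+1}$ is the multiplicity of $\mathbf T$, so it is at least the sum of these two lengths. Filtering by powers of $y_1$ shows that it is at most $\dim\mathbf T/y_1\mathbf T$. Hence
\begin{equation}\label{eqn:mult}
\dim\mathbf T/y_1\mathbf T\ge2D(Y^{B_0})+2D(Y^{B_1}).
\end{equation}
Since $\mathbf H/\mathbf T$ is torsion-free, $\mathbf T/y_1\mathbf T$ injects into $\mathbf H/y_1\mathbf H$. By the Gysin sequence for $y_1$, the latter injects into $\tH_W^*(Y\wedge S^1_+)$, where $\Z_\ell$ rotates $S^1$. The $\Z_\ell$-action on $Y$ extends to a circle action commuting with $G$, so this group is $\tH_G^*(Y)\otimes H^*(S^1)$ as an $\F_\ell[y_2]$-module. Its torsion has dimension $2D(Y)$. Therefore $\dim\mathbf T/y_1\mathbf T\le2D(Y)$, and the claim follows from \eqref{eqn:mult}.
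\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quotient}]
Choose an admissible $(t_0,N_0)$ at which $D$ is maximal, and let $k_0=\lfloor t_0\rfloor$. Fix $m\ge 0$, and set $N=\ell^mN_0$ and $I=(\ell^mk_0,\ell^mk_0+\ell^m)$. By Proposition \ref{prop:torsion} and induction on $m$, $D(Y_t^N)$ is maximal for all non-integer $t\in I$. Applying the inequality once more gives $D(Y_t^{g,N})=0$ for all $t\in I$ with $\ell t\notin\Z$.

Thus the groups $\tH_G^*(Y_t^{g,N})$ form a decreasing family of subspaces of $H^*(BG)$, and the relative group of each critical level in $I$ is the quotient of two consecutive members, shifted by one. Since $H^*(BG)$ has dimension one in each degree, these relative groups together have dimension at most one in each degree.

The critical levels are $t=k/\ell$ with $k\equiv1\bmod\ell$, and each has one critical circle, formed by the paths $x(ts+s_0)$. Let $P_g$ be the linearized return map of the image of $x$ in $S^5/G$, so that $P_g^\ell=P$. The circle at level $k/\ell$ is non-degenerate exactly when $\det(1-P_g^k)\ne0$. By Theorem \ref{thm:main}, the two pairs of eigenvalues of $P_g$ are roots of unity, whose orders $d_1',d_2'$ are multiples of $d_1\ge2$ and $d_2\ge3$. Among $k\equiv1\bmod\ell$, the proportion divisible by neither $d_1'$ nor $d_2'$ is at least
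$$\Big(1-\frac1{d_1'}\Big)\Big(1-\frac1{d_2'}\Big)\ge\frac13.$$
So $I$ contains at least $\ell^m/3-O(1)$ non-degenerate critical levels.

At such a level, the relative group is the suspended cohomology of the Thom space of the negative bundle over the quotient of the critical circle by $G$. The monodromy of this bundle is the shift by $1/k$ composed with $g^{-1}$. Its fixed subspace is the negative space for $k=1$, with cutoff $N/k$. Hence the bundle is orientable if the Morse indices for $k$ and for $1$ have the same parity. This parity is determined by the sign of $\det(1-P_g^k)$, which is positive because $P_g$ is elliptic. Therefore the relative group has dimension $2$.

Finally, the Morse index at level $t$ is $t\Delta+O(1)$, up to a shift depending only on $N$. So all these groups lie in a range of $\ell^m\Delta+O(1)$ degrees, and we obtain
$$\tfrac23\,\ell^m\le\ell^m\Delta+O(1).$$
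Letting $m\to\infty$ gives $\Delta\ge\frac23$, which contradicts Theorem \ref{thm:main}.
\end{proof}

By Proposition \ref{prop:key}, a single orbit on $S^5$ must have local cohomology in odd degree. The remaining case would therefore be excluded by the following homological form of the lacunarity conjecture of Abreu and Macarini \cite{AM}.

\begin{conjecture}
If a Reeb flow on $(S^{2n-1},\xi_{std})$ has finitely many simple closed orbits, then the rational local equivariant cohomology of every closed orbit lies in degrees congruent to $n+1$ mod $2$.
\end{conjecture}

\end{document}
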